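\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{font=\normalfont}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rW}{\mathrm{W}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bK}{\mathbb{K}}
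\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Relaxation of line-tied magnetic fields]{Relaxation of line-tied magnetic fields to smooth equilibria: An approach to Parker's problem by Kelvin--Voigt damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The three-dimensional equations of compressible, viscous, non-resistive magnetohydrodynamics are considered between two plates in which the field lines are anchored. Every smooth line-tied equilibrium satisfying the strict energy principle is shown to be nonlinearly stable under small smooth perturbations, including those which change the braiding of the field lines. The solution is global, its current stays bounded, and it converges faster than any power of time to a $\rC^\infty$ equilibrium with the topology of the initial field. In particular, the current sheets predicted by Parker do not form when a weakly braided field relaxes in this model.
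\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behaviour of a viscous, perfectly conducting gas between two plates in which the magnetic field lines are anchored. The lines can neither break nor slip, so their braiding is conserved while viscosity removes energy. One therefore expects the gas to come to rest in a magnetohydrostatic equilibrium with the topology of the initial field, compare \cite{Mof:85}. Parker \cite{Par:72} argued in 1972 that for almost all braidings there is no smooth equilibrium of this kind, so that the relaxation has to create current sheets. His original argument deals with small perturbations of a uniform field, and it underlies his theory of coronal heating \cite{Par:94}. Whether the conclusion is correct is known as \emph{Parker's problem}; see the survey \cite{PH:20}.

Our aim is to decide this question for the full time-dependent equations in a neighbourhood of \emph{any} smooth equilibrium which is stable in the sense of the energy principle of Bernstein, Frieman, Kruskal and Kulsrud \cite{BFKK:58}. The equilibrium need not be symmetric, current-free or close to a constant field.

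Parker's conclusion has been disputed on the basis of formal expansions \cite{vB:85}, linear theory \cite{ZL:87} and computations \cite{CS:05}. In the reduced MHD approximation, current sheets were related to a loss of stability in \cite{NB:98}. Rigorous results on the static problem include the force-free fields with small current of Bineau \cite{Bin:72}. The static result closest to ours is due to Buffoni and Wahl\'en \cite{BW:19}, who constructed steady Euler flows near a constant flow by a Nash--Moser iteration. In magnetic language, these are equilibria near the uniform field with prescribed connectivity and prescribed pressure on each line. In the opposite direction, for fields tangent to the boundary of a solid torus there are topological obstructions to smooth equilibria \cite{EP:25}. None of these works shows that a braided line-tied field actually relaxes to a smooth state.

For the viscous, non-resistive equations, global solutions near a uniform field in the whole space were obtained in \cite{LXZ:15,AZ:17}. The dynamical result closest to ours is that of Tan and Wang \cite{TW:18}, who treated a uniform vertical field in a layer; see also \cite{JJ:19} for stratified fluids. There the initial state is the image of the equilibrium under a deformation which fixes the plates. The field is thus unbraided, and the limit is the known uniform field. Relaxation for modified equations was studied in \cite{BFV:22,CP:23}.

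We are not aware of a global existence or convergence theorem for braided line-tied data, nor of a nonlinear justification of the energy principle for general line-tied equilibria. Theorem~\ref{thm:main} provides both. By Corollary~\ref{cor:parker}, the braidings which admit a smooth stable equilibrium form an open set containing all weak braidings. This answers Parker's question negatively in the weakly braided regime, for a gas with increasing pressure law. We make no claim about braidings far from every stable equilibrium, nor about the pressureless or incompressible models.

Our starting point is the treatment of Kelvin--Voigt damping by Binz, Hieber and Roy \cite{BHR:26} in a fluid--poroviscoelastic system. For the block $\partial_t^2u=L(u+\delta\partial_tu)$, a triangular change of unknowns separates a parabolic equation from an ordinary differential equation. The latter carries the non-compact part of the spectrum, located at $-1/\delta$, and the remaining spectrum is controlled by the energy identity. In coordinates adapted to the field lines, the magnetized gas is also a Kelvin--Voigt material. The rate $1/\delta$ now becomes a matrix depending on the direction of the wave vector. Its eigenvalues are positive in the direction normal to the plates, and a triangular change of unknowns then controls the normal derivatives. Related devices appear in \cite{MN:83,Hof:95,TW:18}.

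Two difficulties have no counterpart in \cite{BHR:26}. The rate vanishes for wave vectors perpendicular to the field, so there is no spectral gap. Moreover, the final state is unknown, and its existence is part of the problem. We therefore estimate the velocity, which solves the equation linearized at the \emph{current} state. After a Piola transform, the elastic form of this equation involves only $\zeta$, $\partial_3\zeta$ and $\Div\zeta$, and so it behaves well under horizontal differentiation. The transform loses derivatives of the deformation. We recover them at a cost which is polynomial in time, with an exponent independent of the order. This cost is paid by the decay of low norms, as in the two-tier method of Guo and Tice \cite{GT:13}.

The model is described in Section~\ref{sec:model}, the function spaces in Section~\ref{sec:spaces}, and the results in Section~\ref{sec:main}. Section~\ref{sec:KV} derives the Kelvin--Voigt form, whose linearization is examined in Section~\ref{sec:lin}. Section~\ref{sec:spec} contains the triangular change of unknowns and the polynomial bounds, and Section~\ref{sec:decay} the decay estimates. The proofs are completed in Section~\ref{sec:proof}.

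\section{Description of the model}\label{sec:model}

Let $\Omega=\T^2\times(0,1)$ with $\T=\R/2\pi\mathbb Z$; the periods and the height play no role. The density $\rho>0$, the velocity $u$ and the magnetic field $B$ satisfy
\begin{equation}\label{eq:MHD}\tag{MHD}
\left\{\begin{aligned}
\partial_t\rho+\Div(\rho u)&=0&&\text{in }(0,\infty)\times\Omega,\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla p(\rho)&=\Div\mathbb S(\nabla u)+\curl B\times B&&\text{in }(0,\infty)\times\Omega,\\
\partial_tB=\curl(u\times B),\quad\Div B&=0&&\text{in }(0,\infty)\times\Omega,\\
u&=0&&\text{on }(0,\infty)\times\partial\Omega,
\end{aligned}\right.
\end{equation}
with initial data $(\rho_0,u_0,B_0)$. Here $\mathbb S(M)=\mu(M+M^\top)+\lambda(\tr M)I$ with $\mu>0$ and $2\mu+\lambda>0$. The pressure $p\in\rC^\infty(0,\infty)$ satisfies $p'>0$.

A divergence-free field $B$ is called \emph{line-tied} if $B_3>0$ on $\partial\Omega$ and every point of $\overline\Omega$ lies on a field line running from the lower to the upper plate. For instance, this holds if $B_3>0$ on $\overline\Omega$. Let $\gamma$ be the line starting at $(y_h,0)$, and denote its end point by $(f(y_h),1)$. The \emph{invariants} of $(\rho,B)$ are the footpoint map $f$ and the functions
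\[
\beta(y_h)=B_3(y_h,0),\qquad\tau(y_h)=\int_\gamma\frac{\rho}{|B|}\dd s .
\]
They describe the braiding, the magnetic flux and the mass per unit flux, and they are conserved by \eqref{eq:MHD}.

An \emph{equilibrium} is a pair $(\rho,B)$ with $\rho>0$ on $\overline\Omega$ and
\begin{equation}\label{eq:MHS}\tag{MHS}
\nabla p(\rho)=\curl B\times B,\qquad\Div B=0 .
\end{equation}
For a displacement $\varphi$ put $b=\curl(\varphi\times B)$. The second variation of the energy, see \cite{BFKK:58}, is
\[
\delta W(\varphi)=\int_\Omega|b|^2+p'(\rho)\Div(\rho\varphi)\Div\varphi+\curl B\cdot(\varphi\times b)\dd x .
\]
We call the equilibrium \emph{stable} if, for some $c>0$,
\begin{equation}\label{eq:EP}\tag{EP}
\delta W(\varphi)\geq c\|\varphi\|_{\rL^2}^2\qquad\text{for all }\varphi\in\rH^1_0(\Omega;\R^3).
\end{equation}

\section{Functional analytic framework}\label{sec:spaces}

Throughout, $\nabla_h=(\partial_1,\partial_2)$, and $\partial^\alpha=\partial_1^{\alpha_1}\partial_2^{\alpha_2}$ is a \emph{horizontal} derivative. For a function $u$ on $\Omega$ we set $|u|_j=\|u(\cdot,y_3)\|_{\rH^j(\T^2)}$, which is a function of $y_3$. We use the spaces
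\begin{gather*}
\cX^j=\rL^2(0,1;\rH^j(\T^2)),\qquad\cY^j=\rL^\infty(0,1;\rH^j(\T^2)),\\
\cV^j=\{u:u,\nabla u\in\cX^j\},\qquad\cH^j=\{u:u,\nabla u\in\cV^j\}.
\end{gather*}
Since $\rH^2(\T^2)\subset\rL^\infty$, the Moser inequalities \cite[Section 13.3]{Tay:11} give, for $1\leq|\alpha|\leq j$,
\begin{equation}\label{eq:moser}
|uv|_j\lesssim|u|_2|v|_j+|u|_j|v|_2,\qquad
|[\partial^\alpha,u]v|_0\lesssim|u|_3|v|_{j-1}+|u|_j|v|_2 .
\end{equation}
They also give $|\Phi(\cdot,u)-\Phi(\cdot,0)|_j\lesssim|u|_j$ for smooth $\Phi$ and bounded $u$. The fundamental theorem of calculus in $y_3$ yields
\begin{equation}\label{eq:trace}
\|u\|_{\cY^j}^2\lesssim\|u\|_{\cX^j}\|u\|_{\cV^j},
\end{equation}
so $\cV^j$ is an algebra for $j\geq2$. If $u$ vanishes on $\partial\Omega$, then
\begin{equation}\label{eq:poinc}
\|u\|_{\cY^j}\leq\|\partial_3u\|_{\cX^j},\qquad
\|\nabla u\|_{\cY^j}\lesssim\|\nabla^2u\|_{\cX^j},\qquad
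\|u\|_{\cV^{j+1}}^2\lesssim\|u\|_{\cH^j}\|u\|_{\cX^{j+2}},
\end{equation}
the last inequality by integration by parts. For vector fields vanishing on $\partial\Omega$ we put $\|u\|_{*,j}=\|\partial_3u\|_{\cX^j}+\|\Div u\|_{\cX^j}$. Then, for $j\geq1$,
\begin{equation}\label{eq:star}
\|u\|_{\cV^{j-1}}\lesssim\|u\|_{*,j}\lesssim\|u\|_{\cV^j}.
\end{equation}
The space $\mathbb E^j(T)$ consists of all $v$ with
\[
\partial^\alpha v\in\rC([0,T];\rH^2)\cap\rH^1(0,T;\rH^1_0)\cap\rH^2(0,T;\rH^{-1}),\qquad|\alpha|\leq j .
\]
In particular, $v_t\in\rC([0,T];\cX^j)$ for such $v$. Finally, a solution of \eqref{eq:MHD} is \emph{strong} if on bounded time intervals $\rho,\rho^{-1},u,B\in\rL^\infty_t\rW^{1,\infty}_x$ and $\partial_tu,\nabla^2u\in\rL^2_t\rL^\infty_x$.

\section{Statement of the main results}\label{sec:main}

Fix a line-tied equilibrium $(\bar\rho,\bar B)\in\rC^\infty(\overline\Omega)$. We measure the initial perturbation by
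\[
d_\ell=\|(\rho_0-\bar\rho,\,u_0,\,B_0-\bar B)\|_{\rC^\ell(\overline\Omega)} .
\]

\begin{thm}[Relaxation to a smooth equilibrium]\label{thm:main}
Assume \eqref{eq:EP}. There are $\ell_0\in\mathbb N$ and $r_0,C>0$ with the following property. Let $(\rho_0,u_0,B_0)\in\rC^\infty(\overline\Omega)$ satisfy $\Div B_0=0$, $u_0|_{\partial\Omega}=0$ and $d_{\ell_0}\leq r_0$.
\begin{enumerate}[(a)]
\item System \eqref{eq:MHD} has a unique global strong solution, and
\[
\sup_{t\geq0}\|(\rho-\bar\rho,\,u,\,B-\bar B)(t)\|_{\rW^{1,\infty}}\leq Cd_{\ell_0}.
\]
\item There is a stable line-tied equilibrium $(\rho_\infty,B_\infty)\in\rC^\infty(\overline\Omega)$ with the same invariants as $(\rho_0,B_0)$ such that, for every $n\in\mathbb N$,
\[
\sup_{t\geq0}\,(1+t)^n\|(\rho-\rho_\infty,\,u,\,B-B_\infty)(t)\|_{\rW^{1,\infty}}<\infty .
\]
\item The pair $(\rho_\infty,B_\infty)$ is the only smooth equilibrium with these invariants in a fixed $\rC^3$-neighbourhood of $(\bar\rho,\bar B)$.
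\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}[(a)]
\item The current $\curl B$ stays bounded and converges uniformly to a smooth function. Hence no current sheet forms in finite or infinite time.
\item Smallness is needed in one fixed norm only. The invariants of the data may differ from those of $(\bar\rho,\bar B)$, and no higher compatibility conditions are imposed.
\item Apart from marginal cases, \eqref{eq:EP} is necessary even for linear stability, see Remark~\ref{rem:unstable}.
\end{enumerate}
\end{rem}

The consequences for Parker's problem are as follows.

\begin{cor}\label{cor:parker}
\begin{enumerate}[(a)]
\item The smooth triples $(f,\beta,\tau)$ which are the invariants of a smooth, stable, line-tied equilibrium form an open set in the $\rC^\infty$-topology.
\item Theorem~\ref{thm:main} applies to every smooth curl-free line-tied field with constant density. It also applies to every smooth sheared equilibrium $\bar B=(0,\bar B_2(x_1),\bar B_3(x_1))$ with $\bar B_3>0$, however large its current.
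\item Let $f$ be a smooth area-preserving diffeomorphism of $\T^2$ which is sufficiently close to the identity in $\rC^{\ell_0+1}$. Then there is a smooth equilibrium with footpoint map $f$, with $\tau=1$ and with $B_3=1$ on both plates. It attracts all solutions with these invariants whose data are as in Theorem~\ref{thm:main} for $(\bar\rho,\bar B)=(1,e_3)$.
\end{enumerate}
\end{cor}

\section{The MHD system as a Kelvin--Voigt evolution equation}\label{sec:KV}

Let $(\rho,B)$ be smooth and line-tied. The integral curve of $B/\rho$ starting at $(y_h,0)$ reaches the upper plate at time $\tau(y_h)$. Let $X(y)$ be its position at time $y_3\tau(y_h)$. By transversality, $\tau$ is smooth, and $X$ is a smooth bijection of $\overline\Omega$. Put $F=\nabla X$ and $J=\det F$.

Since $\partial_3X=\tau(B/\rho)\circ X$, we have $(\cof F)^\top B\circ X=\tau^{-1}J(\rho\circ X)e_3$. By the Piola identity this field is divergence-free, and it equals $\beta e_3$ at $y_3=0$. With $m=\tau\beta$ we conclude that
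\begin{equation}\label{eq:frozen}
\rho\circ X=\frac mJ,\qquad B\circ X=\frac{\beta\,\partial_3X}{J}.
\end{equation}
In particular $J>0$, and $X$ is a diffeomorphism. We call it the \emph{flux map}. Conversely, let $m,\beta>0$ depend on $y_h$ only, and let $X$ be a diffeomorphism of $\overline\Omega$ fixing the lower plate pointwise. Then \eqref{eq:frozen} defines a line-tied pair with flux map $X$, and its invariants are $X(\cdot,1)$, $\beta$ and $m/\beta$.

Let $(\bar X,\bar m,\bar\beta)$ belong to $(\bar\rho,\bar B)$. In the coordinates $\bar X$, any field close to $\bar B$ has a positive third component. Hence $B_0$ is line-tied for small $r_0$. From now on, $(X_0,m,\beta)$ belong to $(\rho_0,B_0)$.

We use the Lagrangian form of the equations, which goes back to \cite{New:62}. Choose $H$ with $\rho H'-H=p$ and set
\[
W(y,F)=w(y,Fe_3,\det F),\qquad w(y,a,J)=\frac{\beta^2|a|^2}{2J}+JH(m/J).
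\]
With \eqref{eq:frozen}, the function $P=-\partial_Jw=p(\rho)+\frac12|B|^2$ is the total pressure, and
\[
\Sigma:=\partial_FW=(B\otimes B-PI)\cof F .
\]
The Hessian of $w$ in $(a,J)$ is positive definite, because
\begin{equation}\label{eq:convex}
w''[(\dot a,\dot J),(\dot a,\dot J)]=\frac{\beta^2}{J}\Big|\dot a-\frac{\dot J}{J}a\Big|^2+\frac{\rho p'(\rho)}{J}\dot J^2 .
\end{equation}
Put $\bW=\partial_F^2W$ and $\bV M=\mathbb S(MF^{-1})\cof F$. We look for $X=X_0+\xi$ and $v=\xi_t$ with
\begin{equation}\label{eq:KV}\tag{KV}
mv_t=\Div(\Sigma+\bV\nabla v),\qquad v|_{\partial\Omega}=0,\qquad\xi(0)=0,\quad v(0)=v_0:=u_0\circ X_0 .
\end{equation}
If $\xi$ is small in $\rW^{1,\infty}$, then $X(t)$ is a bi-Lipschitz map of $\overline\Omega$ onto itself. Define $\rho$ and $B$ by \eqref{eq:frozen}, and $u$ by $u\circ X=v$. The continuity and induction equations then hold by Cauchy's formula. The Piola identity gives
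\begin{equation}\label{eq:force}
\cF:=\Div\Sigma=J\,(\curl B\times B-\nabla p(\rho))\circ X,
\end{equation}
and it turns \eqref{eq:KV} into the momentum equation.

\smallskip
\noindent\emph{Conventions.} The letter $d$ stands for $d_\ell$, where $\ell$ is large enough in terms of the indices $j,n,N$ of the estimate at hand. Implicit constants may depend on the equilibrium, on these indices and on an upper bound for $d$. They never depend on time. The letter $\Phi$ stands for any smooth function of $(y,\nabla\xi)$ built from $(X_0,m,\beta)$, such as $\Sigma$, $\bV$ or $\bW$. We write $\nabla\Phi$ for its total derivative and $\Phi_0$ for its value at $\xi=0$. Finally, $\eps>0$ is a small number which keeps $J$ positive and is otherwise restricted only by Lemmas~\ref{lem:local} and \ref{lem:coercive}. In particular, it does not depend on $j,n,N$.

\smallskip
The dependence of flows on the vector field, together with the implicit function theorem for $\tau$, shows that $\|(X_0-\bar X,m-\bar m,\beta-\bar\beta)\|_{\rC^j}\lesssim d$. By \eqref{eq:force} and \eqref{eq:MHS}, the initial force $\cF_0=\Div\Sigma_0$ satisfies
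\begin{equation}\label{eq:data}
\|\cF_0\|_{\rC^j}+\|v_0\|_{\rC^j}\lesssim d .
\end{equation}

Define symmetric matrices by $\bA z=(\bV(z\otimes e_3))e_3$ and $\bK z=(\bW(z\otimes e_3))e_3$. Let $\nu=F^{-\top}e_3$. Since the determinant is affine along rank-one lines,
\begin{equation}\label{eq:acoustic}
\bA z\cdot z=J\big(\mu|z|^2|\nu|^2+(\mu+\lambda)(z\cdot\nu)^2\big),\qquad
\bK z\cdot z=w''[(z,Jz\cdot\nu),(z,Jz\cdot\nu)].
\end{equation}
Thus both matrices are positive definite.

We call a solution \emph{regular} on $[0,T]$ if $v\in\mathbb E^j(T)$ and $\nabla^2v\in\rL^2(0,T;\cY^j)$ for all $j$.

\begin{lem}\label{lem:local}
For small $\eps$ and $r_0$ there is $T_0>0$ with the following property. Let $\xi_1,v_1\in\bigcap_j\cH^j$ vanish on $\partial\Omega$, with $\nabla^2\xi_1\in\bigcap_j\cY^j$, $\|\nabla^2\xi_1\|_{\cY^4}\leq\eps$ and $\|v_1\|_{\cH^4}\leq\eps$. Then the equation in \eqref{eq:KV} has a regular solution on $[0,T_0]$ with initial values $(\xi_1,v_1)$.
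\end{lem}

\begin{proof}
Let $\mathbb F$ consist of all $h$ with $\partial^\alpha h\in\rC([0,T_0];\rL^2)\cap\rH^1(0,T_0;\rH^{-1})$ for $|\alpha|\leq4$. The operator $-\Div(\bV_0\nabla\cdot)$ is the pull-back of the Lam\'e operator, so it has smooth coefficients and is coercive on $\rH^1_0$. Apply Lions' theorem \cite[Chapter 3]{LM:72} to the time-differentiated equation, and use elliptic regularity and horizontal difference quotients. It follows that
\[
v\mapsto\big(mv_t-\Div(\bV_0\nabla v),\,v(0)\big)
\]
is an isomorphism from $\mathbb E^4(T_0)$ onto $\mathbb F\times(\cH^4\cap\rH^1_0)$. Its inverse is bounded uniformly for $T_0\leq1$.

Put $\xi=\xi_1+\int_0^tv$. The matrix $\Sigma+(\bV-\bV_0)\nabla v$ has the time derivative $(\bW+\bV_t)\nabla v+(\bV-\bV_0)\nabla v_t$. Since $\cV^4$ is an algebra which multiplies $\cX^4$, its divergence is a smooth $\mathbb F$-valued function of $v$. On the ball of radius $R$ in $\mathbb E^4(T_0)$, its Lipschitz constant is at most $C\eps+C_RT_0^{1/2}$. The contraction principle gives a solution.

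We now use a parameter trick as in \cite{Ang:90}. Translate $(X_0,m,\beta,\xi_1,v_1)$ in $y_h$. The contraction depends smoothly on the translation, and hence so does its fixed point. This fixed point is the translate of $v$, so $v\in\mathbb E^j(T_0)$ for all $j$.

Finally, solve the equation for $\partial_3^2v$, using that $\bA$ is invertible. For $q=\partial_3^2\xi$ this gives $q_t=Lq+h$, where $L\in\rL^\infty_t\cY^j$ and $h\in\rL^2_t\cY^j$ by \eqref{eq:trace}. Gronwall's inequality for fixed $y_3$ shows that $q_t\in\rL^2_t\cY^j$.
\end{proof}

For a regular solution of \eqref{eq:KV} on $[0,T]$ we set
\[
\theta=\|\nabla^2v\|_{\cY^4}+\|v_t\|_{\cV^4},\qquad\theta_1=\|\nabla v\|_{\cY^3},\qquad\chi_j=|\nabla\xi|_j+|\nabla^2\xi|_j .
\]
All estimates of solutions in Sections~\ref{sec:lin}--\ref{sec:decay} are made under the hypothesis
\begin{equation}\label{eq:H}\tag{H}
\mathcal N(T):=\sup_{t\leq T}\big(\|v\|_{\cH^4}+\|v_t\|_{\cX^4}\big)+\|(1+t)^5\theta\|_{\rL^2(0,T)}\leq\eps .
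\end{equation}
It implies $\|\nabla^2\xi\|_{\cY^4}\leq\eps$, $\chi_4\lesssim\eps$ and $\theta_1\lesssim\min\{\theta,\eps\}$. Moreover, $(1+t)^4\theta$ is bounded in $\rL^1\cap\rL^2(0,T)$. Splitting $\Phi=\Phi_0+(\Phi-\Phi_0)$, we obtain from \eqref{eq:moser} that
\begin{equation}\label{eq:tame}
|\Phi u|_j\lesssim|u|_j+|\nabla\xi|_j|u|_2,\qquad
|[\partial^\alpha,\Phi]u|_0\lesssim|u|_{j-1}+|\nabla\xi|_j|u|_2
\end{equation}
for $1\leq|\alpha|\leq j$. The same bounds hold for $\nabla\Phi$, with $\chi_j$ in place of $|\nabla\xi|_j$.

\section{Linearization}\label{sec:lin}

The elastic and viscous forms at a configuration $X$ are the symmetric forms
\[
\cQ(\varphi,\phi)=\int_\Omega\bW\nabla\varphi:\nabla\phi\dd y,\qquad
\cD(\varphi,\phi)=\int_\Omega\bV\nabla\varphi:\nabla\phi\dd y
\]
on $\rH^1_0$. The form $\cQ$ does not control the full gradient, and the derivatives which it does control depend on $X$. The Piola transform removes this dependence. Put
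\[
S=J^{-1}F,\qquad\fq(\zeta,\psi)=\cQ(S\zeta,S\psi),\qquad\fd(\zeta,\psi)=\cD(S\zeta,S\psi),
\]
and write $U=(F,m,\beta)$.

\begin{lem}\label{lem:structure}
Let $U,\nabla_hU\in\rW^{1,\infty}$. Then there are matrices $\mathbf q$ and $\mathbf d$ such that
\[
\fq(\zeta,\psi)=\int_\Omega\mathbf q\,(\zeta,\partial_3\zeta,\Div\zeta)\cdot(\psi,\partial_3\psi,\Div\psi),\qquad
\fd(\zeta,\psi)=\int_\Omega\mathbf d\,(\zeta,\nabla\zeta)\cdot(\psi,\nabla\psi).
\]
The entries which couple two derivatives are smooth functions of $U$. The other entries are linear combinations of $\nabla U$, $\nabla U\otimes\nabla U$ and $\nabla_h\nabla U$, with smooth functions of $U$ as coefficients.
\end{lem}

\begin{proof}
For $\fd$ this is the product rule. Let $\varphi=S\zeta$ and $\phi=S\psi$; by density we may assume that $\varphi,\phi\in\rC_c^\infty(\Omega)$. Write $\nabla_x\varphi=\nabla\varphi\,F^{-1}$. The Piola identity gives $J\Div_x\varphi=\Div\zeta$, and clearly $J\varphi\cdot\nabla_x=\zeta\cdot\nabla$. By the chain rule,
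\begin{equation}\label{eq:Q}
\cQ(\varphi,\phi)=\int_\Omega w''[(\partial_3\varphi,\Div\zeta),(\partial_3\phi,\Div\psi)]\dd y+\mathcal R,
\end{equation}
where
\[
\mathcal R=\int_\Omega P\big(\tr(\nabla_x\varphi\nabla_x\phi)-\Div_x\varphi\Div_x\phi\big)J\dd y
=\int_\Omega P\Div_x(\varphi\cdot\nabla_x\phi-\varphi\Div_x\phi)\,J\dd y .
\]
With $G=F^{-\top}\nabla P$, integration by parts gives
\[
\mathcal R=\int_\Omega G\cdot\varphi\,\Div\psi-G\cdot(\zeta\cdot\nabla\phi)\dd y .
\]
We integrate by parts once more, but only in the horizontal variables:
\[
\mathcal R=\int_\Omega G\cdot\varphi\,\Div\psi-\zeta_3\,G\cdot\partial_3\phi+G\cdot\phi\,(\Div\zeta-\partial_3\zeta_3)+\phi\cdot(\zeta_h\cdot\nabla_hG)\dd y .
\]
It remains to insert $\partial_3\varphi=S\partial_3\zeta+(\partial_3S)\zeta$ and the same formula for $\phi$.
\end{proof}

\begin{lem}\label{lem:coercive}
At a smooth line-tied equilibrium with flux map $X$ one has $\delta W(\varphi)=\cQ(\varphi\circ X,\varphi\circ X)$. Moreover, assume \eqref{eq:EP}, and let $U-\bar U$ and $\nabla_h(U-\bar U)$ be small in $\rW^{1,\infty}$. Then
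\begin{equation}\label{eq:coercive}
\fq(\zeta,\zeta)\geq c\|\zeta\|_{*,0}^2,\qquad\fd(\zeta,\zeta)\geq c\|\zeta\|_{\rH^1}^2\qquad\text{for all }\zeta\in\rH^1_0 .
\end{equation}
In particular, \eqref{eq:coercive} holds under \eqref{eq:H} if $\eps$ and $r_0$ are small.
\end{lem}

\begin{proof}
If $X$ is varied in the direction $\varphi\circ X$, then $\rho$ and $B$ vary by $-\Div(\rho\varphi)$ and $b=\curl(\varphi\times B)$. Since the force vanishes at an equilibrium, differentiating \eqref{eq:force} gives
\[
\Div\big(\bW\nabla(\varphi\circ X)\big)=J\big(\curl b\times B+\curl B\times b+\nabla(p'(\rho)\Div(\rho\varphi))\big)\circ X .
\]
Testing with $-\varphi\circ X$ proves the first claim.

At $U=\bar U$, formulas \eqref{eq:convex} and \eqref{eq:Q} yield the G\aa rding inequality
\begin{equation}\label{eq:garding}
\fq(\zeta,\zeta)\geq c\|\zeta\|_{*,0}^2-C\|\zeta\|_{\rL^2}^2 .
\end{equation}
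A convex combination of \eqref{eq:garding} and \eqref{eq:EP} gives the first bound in \eqref{eq:coercive}. The second one is the coercivity of the Lam\'e operator. By Lemma~\ref{lem:structure}, passing from $\bar U$ to $U$ changes $\mathbf q$ and $\mathbf d$ by a small amount in $\rL^\infty$. Hence both bounds persist.
\end{proof}

Define the commutators $\fq_\alpha$ by $\fq(\zeta,(-\partial)^\alpha\psi)=\fq(\partial^\alpha\zeta,\psi)+\fq_\alpha(\zeta,\psi)$, and define $\fd_\alpha$ in the same way.

\begin{lem}\label{lem:comm}
Assume \eqref{eq:H}. Then $\|\mathbf q_t\|_{\rL^\infty}+\|\mathbf d_t\|_{\rL^\infty}\lesssim\theta$. Let $1\leq|\alpha|\leq j$ and $i\in\{1,2\}$, and let $\zeta,\psi$ vanish on $\partial\Omega$. With $K=\|\xi\|_{\cH^{j+2}}\|\zeta\|_{\cV^2}$,
\begin{align*}
|\fq_\alpha(\zeta,\psi)|&\lesssim(\|\zeta\|_{*,j-1}+K)\|\psi\|_{*,0},\\
|\fd_\alpha(\zeta,\psi)|&\lesssim(\|\zeta\|_{\cV^{j-1}}+K)\|\psi\|_{\rH^1},\\
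|\fd_\alpha(\zeta,\partial_i\psi)|&\lesssim(\|\zeta\|_{\cV^j}+K)\|\psi\|_{\rH^1}.
\end{align*}
\end{lem}

\begin{proof}
Let $a$ be an entry of $\mathbf q$ or $\mathbf d$, and let $a_0$ be its value at $\xi=0$. The derivative $a_t$ is linear in $\nabla v$, $\nabla^2v$ and $\nabla_h\nabla^2v$, with bounded coefficients. This proves the first claim.

The differential operators in Lemma~\ref{lem:structure} have constant coefficients, so $\partial^\alpha$ has to be commuted only with $a$. Since $|a-a_0|_3\lesssim\chi_4\lesssim1$, we have
\[
|[\partial^\alpha,a]u|_0\lesssim|u|_{j-1}+|a-a_0|_j|u|_2 .
\]
If $a$ couples two derivatives, then $\|a-a_0\|_{\cY^j}\lesssim\|\xi\|_{\cH^j}$. Otherwise $\|a-a_0\|_{\cX^j}\lesssim\|\xi\|_{\cH^{j+1}}$. In the latter case one of the two factors is undifferentiated, and we estimate it in $\rL^\infty$ with respect to $y_3$ by \eqref{eq:poinc}. H\"older's inequality in $y_3$ gives the first two bounds. For the third, integrate $\partial_i$ by parts and use $\partial_i[\partial^\alpha,a]u=[\partial^{\alpha+e_i},a]u-(\partial_ia)\partial^\alpha u$.
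\end{proof}

\section{Spectral theory and normal regularity}\label{sec:spec}

We begin with two remarks on the spectrum. They are not needed for the proofs.

\begin{rem}
Let $(\bar\rho,\bar B)=(1,e_3)$. The function $e^{st}\sin(ky_1)\sin(n\pi y_3)e_2$ solves the linearization of \eqref{eq:KV} if
\[
s^2+\mu(k^2+n^2\pi^2)s+n^2\pi^2=0 .
\]
At high frequencies, one root behaves like $-\mu^{-1}n^2\pi^2/(k^2+n^2\pi^2)$. These eigenvalues accumulate at every point of $[-1/\mu,0]$. The point $-1/\delta$ of \cite{BHR:26} has thus become an interval which reaches zero, and there is no uniform exponential decay.
\end{rem}

\begin{rem}\label{rem:unstable}
If $\delta W(\varphi)<0$ for some $\varphi$, there is a growing mode. We follow the argument of \cite{GT:10}. For $s>0$ let $\kappa(s)$ be the minimum of $s\cD(\phi,\phi)+\cQ(\phi,\phi)$ subject to $\int\bar m|\phi|^2=1$. It is attained by \eqref{eq:garding}, and it is concave in $s$, hence continuous. The function $s^2+\kappa(s)$ is negative for small $s$ and positive for large $s$. At a zero, the minimizer $\phi$ gives the solution $e^{st}\phi$ of the linearized equation.
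\end{rem}

In the direction $e_3$ the relaxation does not degenerate. Write
\begin{equation}\label{eq:split}
\cF_t=\Div(\bW\nabla v)=\bK\partial_3^2v+R_1,\qquad
mv_t=\cF+\bA\partial_3^2v+R_2,
\end{equation}
where $R_1$ and $R_2$ are sums of terms $\Phi\nabla_h\nabla v$ and $(\nabla\Phi)\nabla v$. The matrix $\Gamma=\bK\bA^{-1}$ takes over the role of $1/\delta$, and our triangular change of unknowns is
\[
Z=\cF-m\Gamma v .
\]
Eliminating $\partial_3^2v$ from \eqref{eq:split} gives
\begin{equation}\label{eq:Z}
Z_t+\Gamma Z=R:=R_1-\Gamma R_2-m(\Gamma^2+\Gamma_t)v .
\end{equation}
The right-hand side contains neither $\partial_3^2v$ nor $v_t$. We abbreviate $\omega_j=|v|_j+|\nabla v|_{j+1}$.

\begin{lem}\label{lem:Z}
Assume \eqref{eq:H}. For every $j$ there is $c>0$ such that, for almost every $y_3$,
\begin{align}
|Z(t)|_j&\lesssim e^{-ct}d+\int_0^te^{-c(t-s)}(\omega_j+\theta\chi_j)\dd s,\label{eq:Zest}\\
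\chi_j&\lesssim d+|Z|_j+|v|_j+|\nabla\xi|_{j+1}.\label{eq:chi}
\end{align}
If $\|\nabla\xi\|_{\cY^{j+2}}\lesssim1$ on $[0,T]$, then \eqref{eq:Zest} holds with $\theta_1$ in place of $\theta$. Moreover,
\begin{equation}\label{eq:vH}
\|v\|_{\cH^j}\lesssim d+\|v_t\|_{\cX^j}+\|\xi\|_{\cH^j}+\|v\|_{\cX^{j+2}} .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:tame}, we have $|R_1|_j+|R_2|_j+|R|_j\lesssim\omega_j+\theta_1\chi_j$. Fix $y$. A solution of $\dot z=-\Gamma z$ satisfies
\[
\ddt\,\bK^{-1}z\cdot z\leq-2\bA^{-1}z\cdot z+C\theta|z|^2 .
\]
By \eqref{eq:acoustic} and the integrability of $\theta$, the propagator of this equation is bounded by $Ce^{-c(t-s)}$. Apply $\partial^\alpha$ to \eqref{eq:Z}. The second identity in \eqref{eq:split} shows that $|Z|_2\lesssim\theta$, and therefore
\[
|[\partial^\alpha,\Gamma]Z|_0\lesssim|Z|_{j-1}+\theta\chi_j .
\]
Under the additional assumption, the horizontal derivatives of $\Gamma$ up to order $j$ are bounded, and the last term can be dropped. Since $|Z(0)|_j\lesssim d$ by \eqref{eq:data}, Duhamel's formula and induction on $j$ give both versions of \eqref{eq:Zest}. The constant $c$ is decreased at each step.

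Expanding $\Div(\Sigma-\Sigma_0)$, we find
\begin{equation}\label{eq:static}
\cF-\cF_0=\bK\partial_3^2\xi+\Phi\nabla_h\nabla\xi+(\widetilde\Phi-\widetilde\Phi_0)
\end{equation}
with coefficients $\Phi$, $\widetilde\Phi$ of the usual kind. Solving for $\partial_3^2\xi$ and using \eqref{eq:tame} proves \eqref{eq:chi}. The same identity gives $|\cF|_j\lesssim d+\chi_j$. Hence, by \eqref{eq:split},
\[
|\partial_3^2v|_j\lesssim d+|v_t|_j+\chi_j+\omega_j+|\nabla\xi|_j|\partial_3^2v|_2 .
\]
By \eqref{eq:H}, the $\rL^2(0,1)$-norm of the last term is at most $\eps\|\nabla\xi\|_{\cY^j}$. We obtain \eqref{eq:vH} with $\|v\|_{\cV^{j+1}}$ in place of $\|v\|_{\cX^{j+2}}$. The last inequality in \eqref{eq:poinc} completes the proof.
\end{proof}

We next show that each additional derivative costs only a fixed power of $t$. Put
\[
I_j(t)=d^2+\int_0^t\|v\|_{\cV^j}^2\dd s,\qquad\text{so that}\qquad\|\xi(t)\|_{\cV^j}^2\leq tI_j(t).
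\]

\begin{lem}\label{lem:growth}
Assume \eqref{eq:H}. For $j\geq1$,
\begin{equation}\label{eq:growth}
\|v\|_{\cX^j}^2+I_j\lesssim(1+t)^2I_{j-1},\qquad\|\xi\|_{\cH^j}^2\lesssim(1+t)^3I_j .
\end{equation}
\end{lem}

\begin{proof}
Let $|\alpha|\leq j$ and $V=\partial^\alpha\xi$. Then $V$ vanishes on $\partial\Omega$ and at $t=0$, and
\[
\partial_t\partial^\alpha(mv)=\Div(\bV\nabla V_t+\bW\nabla V+R_\alpha)+\partial^\alpha\cF_0,
\]
where $R_\alpha=[\partial^\alpha,\bV]\nabla v+\partial^\alpha(\Sigma-\Sigma_0)-\bW\nabla V$. For $i=1,2$ we have $\partial_i(\Sigma-\Sigma_0)=\bW\nabla\partial_i\xi+(\Phi-\Phi_0)$. Thus \eqref{eq:tame} yields
\[
\|R_\alpha\|_{\rL^2}\lesssim\|v\|_{\cV^{j-1}}+\|\xi\|_{\cV^{j-1}}+\theta\|\xi\|_{\cV^j}.
\]
We test with $m^{-1}\partial^\alpha(mv)=V_t+r$, where $\|r\|_{\rH^1}\lesssim\|v\|_{\cV^{j-1}}$. This gives
\begin{multline*}
\ddt\Big(\int_\Omega m^{-1}|\partial^\alpha(mv)|^2+\cQ(V,V)\Big)+c\|V_t\|_{\rH^1}^2\\
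\lesssim d^2+\|v\|_{\cV^{j-1}}^2+\|\xi\|_{\cV^{j-1}}^2+\|\xi\|_{\cV^j}\|v\|_{\cV^{j-1}}+(\theta+\theta^2)\|\xi\|_{\cV^j}^2 .
\end{multline*}
By Lemma~\ref{lem:coercive}, $\cQ(V,V)\geq0$. Summing over $\alpha$ and integrating in time, we get
\[
\|v\|_{\cX^j}^2+I_j\lesssim(1+t)^2I_{j-1}+t\,I_j^{1/2}I_{j-1}^{1/2}+\int_0^ts(\theta+\theta^2)I_j\dd s .
\]
Young's and Gronwall's inequalities prove the first bound. For the second, take $\rL^2(0,1)$-norms in \eqref{eq:Zest} and \eqref{eq:chi}:
\[
\|\xi\|_{\cH^j}\lesssim\|v\|_{\cX^j}+(1+t)^{1/2}I_{j+1}^{1/2}+\int_0^t\theta\|\xi\|_{\cH^j}\dd s .
\]
Now apply the first bound with $j+1$ in place of $j$, and then Gronwall's inequality.
\end{proof}

\section{Regularity and decay}\label{sec:decay}

The goal of this section is the following a priori estimate.

\begin{thm}\label{thm:apriori}
Assume \eqref{eq:H}. For all $j,n\in\mathbb N$,
\begin{multline*}
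\sup_{t\leq T}\,(1+t)^n\big(\|v\|_{\cH^j}+\|v_t\|_{\cX^j}+\|Z\|_{\cY^j}\big)\\
+\big\|(1+t)^n(\|\nabla^2v\|_{\cY^j}+\|v_t\|_{\cV^j})\big\|_{\rL^2(0,T)}\lesssim d .
\end{multline*}
\end{thm}

Differentiating \eqref{eq:KV} in time gives
\[
mv_{tt}=\Div(\bV\nabla v_t+\bW\nabla v+\bV_t\nabla v).
\]
No reference to a limiting state appears in this equation. We introduce
\[
\zeta=S^{-1}v,\qquad\eta=S^{-1}v_t,\qquad\mathbf m=mS^\top S,\qquad\sigma=\mathbf m\eta .
\]
Testing with $S\psi$, where $\psi\in\rH^1_0$, we arrive at
\begin{equation}\label{eq:sys}
\zeta_t=\eta+g,\qquad\langle\sigma_t,\psi\rangle+\fd(\eta,\psi)+\fq(\zeta,\psi)=\langle h,\psi\rangle,
\end{equation}
with the quadratic terms
\[
g=(S^{-1})_t\,v,\qquad\langle h,\psi\rangle=\int_\Omega mv_t\cdot S_t\psi-\bV_t\nabla v:\nabla(S\psi)\dd y .
\]
We set $a_{-1}=b_{-1}=0$ and
\[
a_j=\|\eta\|_{\cV^j},\qquad b_j=\|\zeta\|_{*,j},\qquad e_j=\|\sigma\|_{\cX^j}+\|\zeta\|_{\cV^j}.
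\]
Then $a_2\lesssim\theta$ and $e_2\lesssim\min\{\theta,1\}$. By \eqref{eq:tame} and \eqref{eq:trace},
\begin{equation}\label{eq:back}
\|v\|_{\cV^j}+\|v_t\|_{\cX^j}\lesssim e_j+e_2\|\xi\|_{\cH^j},\qquad
\|v_t\|_{\cV^j}\lesssim a_j+a_2\|\xi\|_{\cH^j}.
\end{equation}

\begin{lem}\label{lem:energy}
Assume \eqref{eq:H}. Put $\varrho_0=\theta e_0$ and, for $N\geq1$,
\[
\varrho_N=\theta\big(e_N+\|\xi\|_{\cH^{N+2}}+\|v\|_{\cH^N}+\|v_t\|_{\cX^N}\big).
\]
For every $N\geq0$ there is a functional $\mathcal E_N$, comparable to $e_N^2$, such that
\begin{equation}\label{eq:energy}
\ddt\mathcal E_N+c\,(a_N^2+b_N^2)\lesssim\varrho_Ne_N+\varrho_N^2 .
\end{equation}
\end{lem}

\begin{proof}
Write $\varrho=\varrho_N$. Let $|\alpha|\leq j\leq N$, and denote $\partial^\alpha$ by a superscript $\alpha$. The function $g$ has the form $\Phi\,\nabla v\,v$. The functional $h$ pairs $\psi$ with terms $\Phi\,\nabla v\,v_t$ and $\Phi(\nabla\Phi)\nabla v\nabla v$, and it pairs $\nabla\psi$ with terms $\Phi\,\nabla v\nabla v$. Hence \eqref{eq:moser} and \eqref{eq:tame} give
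\[
\|g^\alpha\|_{\rH^1}+\|h^\alpha\|_{\rH^{-1}}\lesssim\varrho .
\]
For $N=0$ this follows directly from $\|\nabla v\|_{\rW^{1,\infty}}\lesssim\theta$. Put $l=a_{j-1}+b_{j-1}+\varrho$. By \eqref{eq:tame},
\[
\mathbf m^{-1}\sigma^\alpha=\eta^\alpha+r,\qquad r=\mathbf m^{-1}[\partial^\alpha,\mathbf m]\eta,\qquad\|r\|_{\rH^1}\lesssim l .
\]
From \eqref{eq:sys} we obtain
\begin{equation}\label{eq:sysa}
\langle\sigma^\alpha_t,\psi\rangle+\fd(\eta^\alpha,\psi)+\fq(\zeta^\alpha,\psi)=\langle h^\alpha,\psi\rangle-\fd_\alpha(\eta,\psi)-\fq_\alpha(\zeta,\psi).
\end{equation}
By Lemma~\ref{lem:comm}, the right-hand side is $O(l\|\psi\|_{\rH^1})$. Since the solution is regular, $\sigma^\alpha\in\rL^2_t\rH^1_0\cap\rH^1_t\rH^{-1}$ and $\zeta^\alpha\in\rH^1_t\rH^1_0$. This justifies the following two tests.

First take $\psi=\mathbf m^{-1}\sigma^\alpha=\zeta^\alpha_t-g^\alpha+r$. For
\[
E^1_\alpha=\frac12\int_\Omega\mathbf m^{-1}\sigma^\alpha\cdot\sigma^\alpha+\frac12\fq(\zeta^\alpha,\zeta^\alpha)
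\]
we find
\[
\ddt E^1_\alpha+\fd(\eta^\alpha,\eta^\alpha)=-\fd(\eta^\alpha,r)+\fq(\zeta^\alpha,g^\alpha-r)+O\big(l(a_j+l)+\theta e_j^2\big).
\]
The last term comes from the time derivatives of the coefficients. The form $\fq$ is bounded with respect to $\|\cdot\|_{*,0}$, and $\theta e_j\leq\varrho$. Therefore
\begin{equation}\label{eq:test1}
\ddt E^1_\alpha+\fd(\eta^\alpha,\eta^\alpha)\lesssim l(a_j+b_j+l)+\varrho e_j .
\end{equation}

Next take $\psi=\zeta^\alpha$. For $E^2_\alpha=\int_\Omega\sigma^\alpha\cdot\zeta^\alpha+\frac12\fd(\zeta^\alpha,\zeta^\alpha)$ we find
\begin{multline*}
\ddt E^2_\alpha+\fq(\zeta^\alpha,\zeta^\alpha)=\int_\Omega\sigma^\alpha\cdot(\eta^\alpha+g^\alpha)+\fd(g^\alpha,\zeta^\alpha)+\langle h^\alpha,\zeta^\alpha\rangle\\
-\fd_\alpha(\eta,\zeta^\alpha)-\fq_\alpha(\zeta,\zeta^\alpha)+O(\theta e_j^2).
\end{multline*}
The dissipation does not control $\|\zeta^\alpha\|_{\rH^1}$. For $\alpha\neq0$ we therefore use the third bound of Lemma~\ref{lem:comm} and \eqref{eq:star}:
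\[
|\fd_\alpha(\eta,\zeta^\alpha)|\lesssim(a_j+\varrho)\|\zeta\|_{\cV^{j-1}}\lesssim(a_j+\varrho)b_j .
\]
The first bound of that lemma gives $|\fq_\alpha(\zeta,\zeta^\alpha)|\lesssim lb_j$. Hence
\begin{equation}\label{eq:test2}
\ddt E^2_\alpha+\fq(\zeta^\alpha,\zeta^\alpha)\lesssim a_j^2+a_jb_j+l(a_j+b_j+l)+\varrho e_j .
\end{equation}

Let $E_j=\sum_{|\alpha|\leq j}(E^1_\alpha+\kappa E^2_\alpha)$ with a small $\kappa>0$. By \eqref{eq:coercive}, $E_j$ is comparable to $e_j^2$. Combining \eqref{eq:test1}, \eqref{eq:test2} and Young's inequality, we get
\[
\ddt E_j+c(a_j^2+b_j^2)\lesssim a_{j-1}^2+b_{j-1}^2+\varrho^2+\varrho e_j .
\]
The functional $\mathcal E_N=\sum_{j\leq N}\kappa_1^jE_j$ has the required properties for small $\kappa_1>0$. No smallness of $\eps$ in terms of $N$ has been used.
\end{proof}

The quantity $\varrho_N$ contains more derivatives than $e_N$. Lemma~\ref{lem:growth} makes up for this loss.

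\begin{lem}\label{lem:bounded}
Assume \eqref{eq:H}. For every $N\geq2$,
\[
\sup_{t\leq T}e_N+\|a_N\|_{\rL^2(0,T)}\lesssim d,\qquad\|\xi\|_{\cH^N}+\|v\|_{\cH^N}\lesssim(1+t)^4d .
\]
\end{lem}

\begin{proof}
Let $M(t)=d+\sup_{s\leq t}e_N(s)$. By \eqref{eq:back} and \eqref{eq:growth},
\[
I_N(t)\lesssim(1+t)M(t)^2+\int_0^t(1+s)^3\theta^2I_N\dd s .
\]
Gronwall's inequality gives $I_N\lesssim(1+t)M^2$. Iterating \eqref{eq:growth}, we obtain
\[
\|\xi\|_{\cH^{N+2}}^2+\|v\|_{\cX^{N+2}}^2\lesssim(1+t)^7I_N\lesssim(1+t)^8M^2 .
\]
Then \eqref{eq:back} and \eqref{eq:vH} show that $\|v_t\|_{\cX^N}+\|v\|_{\cH^N}\lesssim(1+t)^4M$. Consequently $\varrho_N\lesssim\vartheta M$, where $\vartheta=(1+t)^4\theta$. By \eqref{eq:data}, $e_N(0)\lesssim d$. Integrating \eqref{eq:energy} thus yields
\[
M(t)^2+\int_0^ta_N^2\dd s\lesssim d^2+\int_0^t(\vartheta+\vartheta^2)M^2\dd s .
\]
Since $\vartheta$ is bounded in $\rL^1\cap\rL^2$, Gronwall's inequality gives the claim.
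\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apriori}]
Let $N\geq2$ and $L\geq1$. Splitting the horizontal frequencies at $L$ gives
\[
\|\nabla_h\zeta\|_{\rL^2}\lesssim L\|\zeta\|_{\rL^2}+L^{-N}e_N .
\]
By Lemma~\ref{lem:bounded}, it follows that
\[
\mathcal E_0\lesssim L^2(a_0^2+b_0^2)+L^{-2N}d^2 .
\]
Choose $L^2=\kappa s$ and $s=\kappa^{-1}+t$, with $\kappa>0$ small in terms of $N$. Then \eqref{eq:energy} at order zero implies
\[
\ddt\big(s^{N-1}\mathcal E_0\big)+\frac c2s^{N-1}(a_0^2+b_0^2)\lesssim s^{-2}d^2+(\theta+\theta^2)s^{N-1}\mathcal E_0 .
\]
Hence $s^{N-1}e_0^2+\int_0^ts^{N-1}a_0^2\lesssim d^2$ for every $N$. We interpolate with Lemma~\ref{lem:bounded}, using $e_j^2\lesssim e_0e_{2j}$ and $a_j^2\lesssim a_0a_{2j}$. For all $j$ and $n$ this gives
\[
\sup_{t\leq T}\,(1+t)^ne_j+\|(1+t)^na_j\|_{\rL^2(0,T)}\lesssim d .
\]
The norms $\|\xi\|_{\cH^j}$ grow at most like $(1+t)^4$. By \eqref{eq:back}, the last estimate therefore also holds with $\|v\|_{\cV^j}+\|v_t\|_{\cX^j}$ in place of $e_j$, and with $\|v_t\|_{\cV^j}$ in place of $a_j$.

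It remains to treat the normal derivatives. By \eqref{eq:trace} and Lemma~\ref{lem:bounded},
\[
\|\nabla v\|_{\cY^j}^2\lesssim\|v\|_{\cV^j}\|v\|_{\cH^j}\lesssim(1+t)^{-2n}d^2
\]
for all $j$ and $n$. Thus $\omega_j+\theta_1\lesssim(1+t)^{-n}d$ uniformly in $y_3$, and $\|\nabla\xi\|_{\cY^j}\lesssim d$. From \eqref{eq:Zest}, \eqref{eq:chi} and Gronwall's inequality we get $\chi_j\lesssim d$, uniformly in $t$ and $y_3$. The second version of \eqref{eq:Zest} then gives $\|Z\|_{\cY^j}\lesssim(1+t)^{-n}d$. All coefficients in \eqref{eq:split} are now bounded in every $\cY^j$, so that
\[
|\nabla^2v|_j\lesssim|v_t|_j+|Z|_j+\omega_j .
\]
Taking the $\rL^2$- and $\rL^\infty$-norms in $y_3$ completes the proof.
\end{proof}

\section{Global well-posedness and relaxation}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Global existence.} Theorem~\ref{thm:apriori} with $j=4$ and $n=5$ involves only finitely many derivatives of the data. Hence there are $\ell_0$ and $C_0$ such that, for $d_{\ell_0}\leq r_0\leq1$, hypothesis \eqref{eq:H} implies $\mathcal N(T)\leq C_0d_{\ell_0}$. The function $\mathcal N$ is continuous, and $\mathcal N(0)\lesssim d_{\ell_0}$ by \eqref{eq:data}. Choose $r_0$ so small that $\mathcal N(0)$ and $C_0r_0$ are at most $\eps/2$. Then $\mathcal N\leq\eps/2$ as long as the regular solution exists. Lemma~\ref{lem:local} can therefore be applied repeatedly with the same $T_0$, and the solution is global. Theorem~\ref{thm:apriori} now holds on $[0,\infty)$ for \emph{all} $j$ and $n$.

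In particular, $\|\xi\|_{\rW^{2,\infty}}+\|v\|_{\rW^{1,\infty}}\lesssim d_{\ell_0}$. Formula \eqref{eq:frozen} and $u\circ X=v$ define a strong solution of \eqref{eq:MHD} which satisfies the bound in (a).

\emph{Uniqueness.} Let $(\hat\rho,\hat u,\hat B)$ be the difference of two strong solutions, numbered $1$ and $2$. Test the three difference equations with $\hat\rho$, $\hat u$ and $\hat B$. Integrate by parts in the transport terms, the pressure term and the Maxwell stress. For $E=\int_\Omega\hat\rho^2+\rho_1|\hat u|^2+|\hat B|^2$ this gives
\[
\ddt E+c\|\nabla\hat u\|_{\rL^2}^2\leq C(1+\|\partial_tu_2\|_{\rL^\infty})E+CE^{1/2}\|\nabla\hat u\|_{\rL^2}
\]
on bounded time intervals. Hence $E=0$.

\emph{The limit.} Put $\xi_\infty=\int_0^\infty v\dd t$ and $X_\infty=X_0+\xi_\infty$. By Theorem~\ref{thm:apriori}, for all $\alpha$ and $n$,
\begin{equation}\label{eq:conv}
\|\partial^\alpha(\xi(t)-\xi_\infty)\|_{\rW^{2,\infty}}+\|v(t)\|_{\rW^{1,\infty}}\lesssim(1+t)^{-n}d .
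\end{equation}
Moreover, $\cF=Z+m\Gamma v\to0$, so the force vanishes at $X_\infty$. By \eqref{eq:static},
\[
\partial_3^2\xi_\infty=-\bK^{-1}\big(\cF_0+\Phi\nabla_h\nabla\xi_\infty+\widetilde\Phi-\widetilde\Phi_0\big),
\]
where the coefficients are evaluated at $\xi_\infty$. Suppose that all horizontal derivatives of $\xi_\infty$ lie in $\rW^{k,\infty}$. By this identity they then lie in $\rW^{k+1,\infty}$. Starting from $k=2$, we find that $\xi_\infty\in\rC^\infty(\overline\Omega)$ and $\|\xi_\infty\|_{\rC^k}\lesssim d$ for every $k$. We enlarge $\ell_0$ and decrease $r_0$ so that $\xi_\infty$ is small in $\rC^4$.

Define $(\rho_\infty,B_\infty)$ by \eqref{eq:frozen} with $X=X_\infty$. This is a smooth line-tied equilibrium by \eqref{eq:force}, and it is stable by Lemma~\ref{lem:coercive}. It has the invariants of $(\rho_0,B_0)$, because $X_\infty=X_0$ on $\partial\Omega$. Next,
\[
(B-B_\infty)\circ X=(B\circ X-B_\infty\circ X_\infty)+(B_\infty\circ X_\infty-B_\infty\circ X).
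\]
By \eqref{eq:frozen}, \eqref{eq:conv} and the smoothness of $B_\infty$, both terms are $O((1+t)^{-n})$ in $\rW^{1,\infty}$. The same argument applies to $\rho$. The maps $X(t)$ are uniformly bi-Lipschitz, and (b) follows.

\emph{Local uniqueness of the limit.} Consider two smooth equilibria which have the same invariants and are $\rC^3$-close to $(\bar\rho,\bar B)$. They have the same $m$ and $\beta$. Their flux maps $X_1$ and $X_2$ are $\rC^3$-close to $\bar X$ and agree on $\partial\Omega$. Let $\varphi=X_1-X_2$, and let $\cQ_s$ be the elastic form at $X_2+s\varphi$. Then
\[
0=\int_\Omega\big(\Sigma(\nabla X_1)-\Sigma(\nabla X_2)\big):\nabla\varphi\dd y=\int_0^1\cQ_s(\varphi,\varphi)\dd s\geq c\|\varphi\|_{\rL^2}^2
\]
by Lemma~\ref{lem:coercive}. Hence $X_1=X_2$, which proves (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:parker}]
(a) Let $(f,\beta,\tau)$ be smooth and $\rC^{\ell_0+1}$-close to the invariants $(\bar f,\bar\beta,\bar\tau)$ of a stable equilibrium. Put $m=\tau\beta$ and
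\[
X_0(y)=\bar X\big(y_h+y_3(\bar f^{-1}(f(y_h))-y_h),\,y_3\big).
\]
Then \eqref{eq:frozen} defines a pair $(\rho_0,B_0)$ with invariants $(f,\beta,\tau)$. It is $\rC^{\ell_0}$-close to $(\bar\rho,\bar B)$, and we apply Theorem~\ref{thm:main} with $u_0=0$.

(b) If $\curl\bar B=0$ and $\bar\rho$ is constant, then
\[
\delta W(\varphi)=\|b\|_{\rL^2}^2+\bar\rho p'(\bar\rho)\|\Div\varphi\|_{\rL^2}^2 .
\]
Moreover, $\bar B\cdot\nabla\varphi-\varphi\cdot\nabla\bar B=b+\bar B\Div\varphi$. This is a linear ordinary differential equation along the field lines, with zero initial values on the lower plate. Hence $\|\varphi\|_{\rL^2}^2\lesssim\delta W(\varphi)$.

For a sheared equilibrium, $\bar B\cdot\nabla\bar B=0$, so the total pressure is constant. Thus $\mathcal R=0$ in \eqref{eq:Q}, and \eqref{eq:EP} follows from \eqref{eq:convex} and \eqref{eq:poinc}.

(c) Apply the construction in (a) to $(\bar\rho,\bar B)=(1,e_3)$ with $\beta=\tau=1$. By \eqref{eq:frozen}, $B_3\circ f=1/\det\nabla f=1$ on the upper plate. The last assertion follows from Theorem~\ref{thm:main}(b) and (c).
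\end{proof}

\end{document}
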